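\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\calm{\mathcal{M}}
\def\cale{\mathcal{E}}
\def\ep{\varepsilon}
\def\Ih{\widehat I}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\od}{{\rm odd}}
\newcommand{\ev}{{\rm even}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\begin{document}

\title[Instantons, ruled orbifolds, and L-spaces]{Instantons, ruled orbifolds, and rational homology cobordism to L-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We exhibit Brieskorn spheres which are not rationally homology cobordant to any instanton L-space, and show that the quotient of the rational homology cobordism group by the instanton L-spaces is not finitely generated. The proof combines the Chern-Simons filtration with a wall-crossing calculation on a ruled orbifold.
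\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

From the point of view of Floer theory, the simplest rational homology 3-spheres are the L-spaces, whose Floer homology has the least rank allowed by its Euler characteristic. Can the excess Floer homology of an arbitrary rational homology sphere always be removed by a smooth homology cobordism? For $\Z/2$ homology cobordisms the answer is known to be negative.

\medskip
\noindent{\bf Theorem} ({\bf Hendricks-Manolescu} \cite{HM}){\bf .} {\em The Brieskorn sphere $\Sigma(2,3,7)$ is not $\Z/2$ homology cobordant to a Heegaard Floer L-space.}
\medskip

The proof needs a spin structure on the cobordism, and indeed $\Sigma(2,3,7)$ bounds a rational homology ball \cite{FSball}. To our knowledge it has remained open, for every version of Floer homology, whether each class in the rational homology cobordism group $\Theta^3_\Q$ contains an L-space.

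In this article we settle the question for instanton homology. A rational homology sphere $L$ is an {\em instanton L-space} if its framed instanton homology satisfies $\dim I^\#(L;\Q)=|H_1(L;\Z)|$. This condition is preserved by connected sum and by reversal of orientation, so the classes of instanton L-spaces form a subgroup $\Theta_L\subset\Theta^3_\Q$.

\medskip
\noindent{\bf Theorem 1.} {\em Let $q\ge43$ be a prime congruent to $3$ modulo $8$, and let $r>200q^4$ satisfy $(q-4)r\equiv1$ modulo $2q$. Then $\Sigma(2,q,r)$ is not rationally homology cobordant to any instanton L-space.}

\medskip
\noindent{\bf Theorem 2.} {\em The subgroup of $\Theta^3_\Q/\Theta_L$ generated by these Brieskorn spheres is not finitely generated.}
\medskip

Instanton L-spaces include the lens spaces, the Poincar\'e sphere, and the branched double covers of quasi-alternating links \cite{Scaduto}. They also include all Heegaard Floer L-spaces which bound almost-rational plumbings \cite{ABDS}. Kronheimer and Mrowka \cite{KM} conjecture that $I^\#$ and $\widehat{HF}$ always have the same rank. Granting this, both theorems hold for Heegaard Floer L-spaces as well; we do not prove that version unconditionally.

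Smaller subgroups are better understood. Aceto, Celoria and Park \cite{ACP} showed that an integer homology sphere which is rationally homology cobordant to a sum of lens spaces bounds a rational ball. Chern-Simons invariants were used to prove independence results by Furuta \cite{Furuta} and Fintushel-Stern \cite{FS}. Daemi \cite{Daemi} and Nozaki-Sato-Taniguchi \cite{NST} developed the resulting filtration of Floer's complex, and \cite{NST} contains homology spheres which bound no definite 4-manifold. A comparison of smallest Chern-Simons invariants does not suffice for our purposes, since these are arbitrarily small already for lens spaces.

Instead we study all rational homology cobordisms from $Y=\Sigma(2,q,r)$ to itself. A cobordism which passes through an L-space acts nilpotently on Fr\o yshov's reduced instanton homology of $Y$. We show that no cobordism does so (see Theorem \ref{rigid} for a stronger statement). The idea of isolating the part of Floer homology which survives every self-cobordism comes from the connected Heegaard Floer homology of Hendricks, Hom and Lidman \cite{HHL}. Here the Chern-Simons filtration takes the place of their involution.

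The argument runs as follows. Counting the ends of a moduli space with a single reducible point, as in \cite{FSpseudo,FS}, we find a flat connection $\alpha$ which every self-cobordism must preserve to leading order. Wall-crossing on the double of the Seifert mapping cylinder shows that many iterates of Floer's $u$-map on $\alpha$ still have positive Chern-Simons invariant, and so these are preserved too. But Fr\o yshov's invariant of $Y$ equals one, which leaves room for only two dimensions outside the reduced group.

\section{Floer homology and rational homology cobordisms}

All manifolds are smooth and oriented, and all Floer groups have rational coefficients. The energy of a connection is normalized so that the basic instanton on $S^4$ has energy $1$. Brieskorn spheres are oriented as boundaries of negative definite plumbings, and $P=\Sigma(2,3,5)$.

\subsection{The reduced group}\label{reduced}
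We recall what we need from \cite{Froyshov} and \cite[Chapter 7]{Dbook}. Let $Y$ be an integer homology sphere with trivial connection $\theta$, and let $(C(Y),d)$ be Floer's $\Z/8$-graded complex, with homology $I(Y)$. Counting trajectories to and from $\theta$ defines chain maps $\delta_1:C_1(Y)\to\Q$ and $\delta_2:\Q\to C_4(Y)$. Evaluating the first Pontryagin class of the base point fibration on 4-dimensional moduli spaces defines a map $v$ of degree $-4$, which commutes with $d$ up to a non-zero multiple of $\delta_2\delta_1$.

Fr\o yshov's invariant $h(Y)\in\Z$ is positive exactly when $\delta_1$ is non-zero on $I(Y)$. In that case $\delta_2(1)$ is a boundary, so $v$ becomes a chain map after adding a term $b\,\delta_1$ with $b\in C(Y)$. Write $u$ for the induced map on $I(Y)$; its restriction to $\ker\delta_1$ does not depend on $b$. The {\em reduced group} is then
$$\Ih(Y)=\bigcap_{l\ge0}\ker(\delta_1u^l)\subset I(Y).$$
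Note that it contains $I_\ev(Y)$. On any group on which $u$ acts, we set
$$\ep=u^2-64.$$

\begin{theorem}[Fr\o yshov \cite{Froyshov}]\label{fro}\hfill
\begin{enumerate}
\item The invariant $h$ is additive under connected sum, $h(-Y)=-h(Y)$, $h(P)=1$, and $\Ih(P)=0$.
\item If there is a negative definite cobordism from $Y$ to $Y'$ with trivial first homology, then $h(Y)\le h(Y')$.
\item If $Y$ is $\pm1$ surgery on a genus one knot in $S^3$, then $|h(Y)|\le1$.
\item If $h(Y)>0$, then $\Ih(Y)$ has codimension $2h(Y)$ in $I(Y)$, and $\ep$ is nilpotent on $\Ih(Y)$.
\end{enumerate}
\end{theorem}

Let $W$ be a rational homology cobordism from $Y$ to itself, and put $c=|H_1(W;\Z)|$. Counting irreducible instantons of index zero on $W$ defines a chain map $\phi$ of degree zero. Allowing one limit to be $\theta$ defines maps $\Delta_1:C(Y)\to\Q$ and $\Delta_2:\Q\to C(Y)$. With suitable signs and normalizations,
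\begin{equation}\label{cob}
\delta_1\phi=c\,\delta_1+\Delta_1d,\qquad \phi v-v\phi=\Delta_2\delta_1+\delta_2\Delta_1+d\psi+\psi d
\end{equation}
for some map $\psi$. See \cite{Froyshov}, and \cite[Section 2]{Daemi} for the case $c\ne1$. In particular, if $h(Y)>0$ then $\phi$ preserves $\Ih(Y)$ and commutes with $u$ there.

\subsection{The Chern-Simons filtration}\label{filtration}
Suppose now that $Y=\Sigma(a_1,a_2,a_3)$, and put $a=a_1a_2a_3$. By \cite{FS}, the irreducible flat $SU(2)$ connections on $Y$ are non-degenerate, have odd degree, and have Chern-Simons invariants in $\frac1{4a}\Z$. Hence $d=0$ and $\delta_2=0$.

By a {\em generator} we mean an irreducible flat connection $\alpha$, taken modulo gauge transformations of degree zero. Its degree $|\alpha|\in\Z$ and its Chern-Simons invariant $\cs(\alpha)\in\R$ are the index and the topological energy of a connection on $\R\times Y$ running from $\alpha$ to $\theta$. The generators span a $\Z$-graded module $\widetilde C(Y)$ over $\Q[t^{\pm1}]$, where $t$ raises the degree by $8$ and $\cs$ by $1$. The maps above lift to homogeneous $t$-linear maps, and setting $t=1$ identifies each $\widetilde C_i(Y)$ with $I_i(Y)$.

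Let $F_\ell\subset\widetilde C(Y)$ be the span of the generators with $\cs\le\ell$. Instantons have non-negative energy, and non-constant trajectories have positive energy. Therefore, as in \cite{Daemi,NST},
\begin{equation}\label{filt}
v(F_\ell)\subset F_\ell,\qquad \phi(F_\ell)\subset F_\ell,\qquad \Delta_2(1)\in F_0,\qquad \delta_1(F_0\cap\widetilde C_1(Y))=0.
\end{equation}
Transversality is achieved with the usual holonomy perturbations, chosen on $\R\times Y$ to vanish near the flat connections. We take them so small that the error in each energy inequality is less than $\frac1{4a}$. All topological energies below lie in $\frac1{4a}\Z$, so the inequalities hold without error.

\subsection{Connected sums}\label{sums}
Call a closed connected 3-manifold $Z$ {\em admissible} if it is equipped with a $U(2)$ bundle whose first Chern class is odd on some surface. Its Floer homology $I(Z)$, defined using gauge transformations of determinant one, carries a relative $\Z/8$ grading, an absolute $\Z/2$ grading, and an operator $u$. For the 3-torus, $I(T^3)$ is 2-dimensional, lies in a single parity, and $u$ has eigenvalues $8$ and $-8$. We normalize the $\Z/2$ gradings so that $I(T^3)$ is even.

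If $M$ is a rational homology sphere then $M\#Z$ is admissible. A rational homology cobordism $W$ from $M$ to $M'$ can be summed with $[0,1]\times Z$ along an arc, giving an even map
$$W^\sharp:I(M\#Z)\to I(M'\#Z).$$
These maps commute with $u$ and respect composition. The group $I(M\#T^3)$ is the sum of two copies of $I^\#(M)$, and $I^\#(M)$ has Euler characteristic $|H_1(M;\Z)|$ \cite{Scaduto}. Thus
\begin{equation}\label{Lspace}
L\text{ is an instanton L-space if and only if }I_\od(L\#T^3)=0.
\end{equation}

For an integer homology sphere $Y$, the 1-handle and 3-handle cobordisms between $Y\sqcup Z$ and $Y\#Z$ induce maps
$$J:I(Y)\otimes I(Z)\to I(Y\#Z),\qquad S:I(Y\#Z)\to I(Y)\otimes I(Z).$$
The map $J$ is odd and $S$ is even. We use Fukaya's connected sum theorem \cite{Fukaya}, \cite[Section 7.4]{Dbook}, in the version for admissible bundles given in \cite[Section 9]{Scaduto}. It states that $C(Y\#Z)$ is chain homotopy equivalent to
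$$\big(C(Y)\otimes C(Z)\big)\oplus\big(C(Y)[3]\otimes C(Z)\big)\oplus C(Z).$$
Up to signs, the off-diagonal components of the differential are $v\otimes1+1\otimes v$ from the first summand to the second, $\delta_1\otimes1$ from the first to the third, and $\delta_2\otimes1$ from the third to the second. Under the equivalences constructed there, $J$ is induced by the inclusion of the second summand, and $S$ by the projection to the first.

\begin{prop}\label{exact}
Suppose that $h(Y)>0$, and let
$$T=u\otimes1+1\otimes u:\ker\delta_1\otimes I(Z)\to I(Y)\otimes I(Z).$$
Then $\ker T\subset\Ih(Y)\otimes I(Z)$, and there is an exact sequence
$$0\to\coker T\xrightarrow{\ J\ }I(Y\#Z)\xrightarrow{\ S\ }\ker T\to0.$$
\end{prop}

\begin{proof}
Since $\delta_2(1)$ is a boundary, a change of basis removes the component $\delta_2\otimes1$ and corrects $v$ as in Section \ref{reduced}. The complex is then the mapping cone of a chain map which induces $(u\otimes1+1\otimes u,\ \delta_1\otimes1)$ on homology. Because $\delta_1$ is onto, this map has the same kernel and cokernel as $T$. Finally, $\ker T$ is invariant under $1\otimes u$, hence under $u\otimes1$, and it is annihilated by $\delta_1\otimes1$. So it lies in $\Ih(Y)\otimes I(Z)$.
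\end{proof}

\begin{lemma}\label{natural}
The following hold up to signs, which will play no role.
\begin{enumerate}
\item The maps $J$ and $S$ intertwine $u$ with $1\otimes u$.
\item If $W$ is a rational homology cobordism from $Y$ to itself, then $SW^\sharp=(\phi\otimes1)S$ and $W^\sharp J=J(\phi\otimes1)$.
\item If $Z=Y'\#Z'$ with $Y'$ an integer homology sphere, then the maps $J$ and $S$ for $Y$ commute with the map $S$ for $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each identity in (2) and (3) compares two decompositions of a single cobordism. That cobordism has an admissible end, and so carries no reducibles. The usual neck-stretching argument applies once we exclude broken instantons which pass through a trivial connection.

Such a broken instanton has at least two irreducible pieces: the one with the admissible ends, and one with an irreducible limit at a homology sphere end. Each trivial limit adds $3$ to the index, and a reducible piece on $W$ has index at least $-3$. So the total index is at least $3$, and these configurations do not occur in families of dimension at most one.

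For (1), move the base point along a path joining the two admissible ends. A 4-dimensional moduli space can break through $\theta$ at the end $Y$, but then the piece containing the path has index zero. Such pieces miss a generic one-parameter family of conditions of codimension four.
\end{proof}

\subsection{The obstruction}
We can now state the property of L-spaces which our examples will violate.

\begin{theorem}\label{nilp}
Let $Y$ be an integer homology sphere with $h(Y)>0$. Let $W$ be the composite of rational homology cobordisms from $Y$ to $L$ and from $L$ to $Y$, where $L$ is an instanton L-space. Then $\phi$ is nilpotent on $\Ih(Y)$.
\end{theorem}

\begin{proof}
Take $Z=T^3$. By (\ref{Lspace}), $W^\sharp$ vanishes on $I_\od(Y\#T^3)$. Let $V=\bigcap_m\phi^m(\Ih(Y))$. By Fitting's lemma, $V$ is a graded direct summand of $\Ih(Y)$ as a module over $u$ and $\phi$, and $\phi$ is invertible on $V$.

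The eigenvalues of $u$ on $V$ lie in $\{8,-8\}$, and both values occur on $I(T^3)$. So if $V_p\ne0$ for a parity $p$, then the restriction of $T$ to $V_p\otimes I(T^3)$ has non-zero kernel and cokernel, and $\phi\otimes1$ is invertible on both. If $p$ is odd, this kernel lies in $S(I_\od(Y\#T^3))$. If $p$ is even, this cokernel is a summand of $\coker T$, since $I_\ev(Y)\subset\Ih(Y)$, and $J$ embeds it in $I_\od(Y\#T^3)$. Either case contradicts Lemma \ref{natural}(2). Hence $V=0$.
\end{proof}

\section{Brieskorn examples}\label{examples}

We fix the following data throughout this section.
\begin{center}
{\em The integer $q=8s+3$ is prime, $s\ge4$, $r>200q^4$, and $(q-4)r=2qw+1$ with $w\in\Z$.}
\end{center}
Put $Y=\Sigma(2,q,r)$, $(a_1,a_2,a_3)=(2,q,r)$, $a=2qr$, and
$$k=4s+1=\tfrac{q-1}2,\qquad(\rho_1,\rho_2,\rho_3)=\big(\tfrac12,\tfrac2q,\tfrac wr\big).$$
Then $\rho_1+\rho_2+\rho_3=1-\frac1a$. So $Y$ is obtained by $-1$ surgery on an unknot together with $-1/\rho_i$ surgeries on three of its meridians.

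\subsection{A bound for the Fr\o yshov invariant}

\begin{lemma}\label{hbound}
$h(Y)\le1$.
\end{lemma}

\begin{proof}
Blow down the central unknot, and then the first meridian, whose framing has become $-1$. This leaves the positive $(2,4)$ torus link $A\cup U$, where $A$ has coefficient $2-\frac q2$. The knot $A$ is the closure of a 2-braid with one positive crossing and axis $U$. After $s$ positive Rolfsen twists about $U$, it becomes the closure of a 2-braid with $2s+1$ positive crossings, and its coefficient is $2-\frac q2+4s=\frac12$.

Attach $-1$-framed 2-handles to $[0,1]\times Y$ along crossing circles at $s$ of these crossings. These circles have zero linking number with $A$, with $U$, and with each other. We obtain a negative definite cobordism, with trivial first homology, from $Y$ to an integer homology sphere $Y'$. Blowing down the circles makes the $s$ crossings negative. Thus $Y'$ is surgery on the $(2,4)$ torus link, with coefficient $\frac12$ on $A$.

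The exterior of this link is Seifert fibered over an annulus, with one singular fiber of order $2$. The fibers have slope $2$ on $A$, which is at distance $3$ from $\frac12$. Hence $Y'$ is $S^3$ or $\pm\Sigma(2,3,6m\pm1)$ for some $m$. The latter manifolds are $\pm1$ surgeries on twist knots, so Theorem \ref{fro} gives $h(Y)\le h(Y')\le1$.
\end{proof}

\subsection{Calculation of degrees}
Let $N$ be the mapping cylinder of the Seifert fibration $Y\to S^2(2,q,r)$, with a cylindrical end attached along $Y$. It is a negative definite orbifold with three cone points, of orders $2,q,r$, and its smooth part has trivial first homology. Its orbifold line bundles are the powers of a single bundle $\Lambda$. This bundle has faithful isotropy at each cone point, and its Euler class satisfies $e\cdot e=-\frac1a$.

We use the gauge theory of such orbifolds from \cite{FSpseudo,FS}. In particular, a bubble at a cone point of order $a_i$ carries energy at least $1/a_i$.

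Let $E_K$ be the $SO(3)$ bundle $\Lambda^K\oplus\R$, with the trivial connection at infinity. It has energy $K^2/4a$, and the index of its deformation operator is
\begin{equation}\label{index}
R(K)=\tfrac{2K^2}a-3+m(K)+\sum_{i=1}^3\sigma_i(K).
\end{equation}
Here $m(K)$ is the number of $a_i$ which do not divide $K$, and
$$\sigma_i(K)=-\tfrac2{a_i}\sum_{l=1}^{a_i-1}\cot\big(\tfrac{\pi l}{a_i}\big)\cot(\pi l\rho_i)\sin^2(\pi lK\rho_i).$$
This formula is due to Fintushel and Stern \cite{FSpseudo}; see Hedden-Kirk \cite[Sections 2 and 3]{HK} for its derivation on manifolds with cylindrical ends. The function $\sigma_i$ is even and has period $a_i$.

Let $\saw x=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw x=0$ for $x\in\Z$. We combine the identity
$$2\cot y\,\big(\sin^2Ky-\sin^2(K-1)y\big)=\sin2Ky+\sin2(K-1)y$$
with Eisenstein's formula $\saw{\frac xn}=-\frac1{2n}\sum_{l=1}^{n-1}\cot(\frac{\pi l}n)\sin(\frac{2\pi lx}n)$. For $K>0$ this gives
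$$\sigma_i(K)=4\sum_{j=1}^K\saw{j\rho_i}-2\saw{K\rho_i}.$$
In particular $\sigma_1=0$ and $|\sigma_2|\le2q$. Setting $\eta_j=\frac{2j}a+2\sum_i\saw{j\rho_i}$, we obtain
\begin{equation}\label{walk}
\tfrac{2K^2}a+\sigma_2(K)+\sigma_3(K)=2\sum_{j=1}^K\eta_j-\eta_K.
\end{equation}

For $0<j<r$ we have $j\rho_3=\frac j2-\frac{2j}q-\frac ja$ and $0<\frac ja<\frac1{2q}$. Substituting, we find
\begin{equation}\label{eta}
\eta_j=\begin{cases}
-1&\text{if $j$ is odd and }\saw{2j/q}<0,\\
\phantom{-}1&\text{if $j$ is odd and }\saw{2j/q}>0,\text{ or if }2q\mid j,\\
\phantom{-}0&\text{otherwise.}
\end{cases}
\end{equation}
In this range $\eta_j$ has period $2q$, and its sum over a period is $1$. For odd $K$ with $0<K\le k$, equations (\ref{index})--(\ref{eta}) give
\begin{equation}\label{valley}
R(K)=\begin{cases}-K&\text{if }K\le2s-1,\\ K-4s&\text{if }2s+1\le K\le k.\end{cases}
\end{equation}
Thus $R$ descends to $1-2s$ and then climbs back, reaching the value $1$ at $K=k$.

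\begin{lemma}\label{low}
Let $\alpha$ be a generator with $|\alpha|\le1$ and $0<\cs(\alpha)\le k^2/4a$. Then there is an odd integer $K$ with $0<K\le k$ such that $\cs(\alpha)=K^2/4a$ and $|\alpha|=R(K)$. For each $K$ there is at most one such generator.
\end{lemma}

\begin{proof}
The adjoint representation of $\alpha$ kills the regular fiber, so it extends to a flat $SO(3)$ orbifold connection on $N$. Since $N$ retracts onto the base 2-orbifold, the underlying bundle has a nowhere zero section, and is therefore isomorphic to $E_n$ for some $n$. By irreducibility the isotropy is non-trivial at all three cone points, so $m(n)=3$. The flat connection on $N$ has vanishing twisted cohomology and hence index zero. Additivity of energy and index gives, as in \cite{FS},
\begin{equation}\label{congr}
4a\cs(\alpha)\equiv n^2\pmod{4a},\qquad|\alpha|-8\cs(\alpha)=\sigma_2(n)+\sigma_3(n).
\end{equation}

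Choose $K$ with $0<K<r/2$ and $K\equiv\pm n$ modulo $r$. By (\ref{eta}) we have $\sum_{j\le K}\eta_j\ge\frac K{2q}-1-q$. Also $2K^2/a\le K/2q$. So (\ref{walk}) gives
$$\sigma_3(n)=\sigma_3(K)\ge\tfrac K{2q}-4q-3.$$
The second equation in (\ref{congr}) now yields $1\ge\frac K{2q}-6q-3$. Hence $K\le13q^2$, and so $K^2<r$.

The integers $4a\cs(\alpha)$ and $K^2$ are congruent modulo $r$, and both lie strictly between $0$ and $r$. They are therefore equal, and $K\le k$. It follows that $K^2\equiv n^2$ modulo $8q$. So $K$ is odd and, since $q$ is prime, $K\equiv\pm n$ modulo $q$. Thus $\sigma_2(n)=\sigma_2(K)$, and $|\alpha|=R(K)$.

We have also shown that $K$ determines the rotation angles of the holonomies $x_2,x_3\in SO(3)$ around the cone points of orders $q$ and $r$. Their product is a half turn. Lift $x_2$ and $x_3$ to elements of $SU(2)$ with positive trace. Then the traces of $x_2$, $x_3$ and $x_2x_3$ are known, and they determine the pair up to conjugacy. This determines the flat connection, and the value of $\cs$ determines the generator.
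\end{proof}

When it exists, we denote this generator by $\alpha_K$.

\subsection{The mapping cylinder}
The next proposition uses the end count of Fintushel and Stern \cite{FS}. The energy involved may exceed $1/r$, so bubbling at the third cone point needs a separate argument.

\begin{prop}\label{delta}
The generator $\alpha_k$ exists, and $\delta_1(\alpha_k)\ne0$.
\end{prop}

\begin{proof}
Consider the moduli space $\calm$ of instantons on $E_k$. It has dimension $R(k)=1$. A reduction of $E_k$ has Euler class $Ke$ with $K^2=k^2$, so $\calm$ contains exactly one reducible point. After a small perturbation, $\calm$ is a 1-manifold whose only boundary point is this reducible.

A divergent sequence in $\calm$ has a subsequence converging to an instanton $A$ on $N$, together with bubbles and a chain of trajectories on $\R\times Y$. The energy $k^2/4a$ is less than $1/q$, so bubbles can occur only at the cone point of order $r$.

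Suppose that $A$ is reducible. Then it comes from $\Lambda^K$, where $K^2\le k^2$ and $K\equiv\pm k$ modulo $q$. As $k<q/2$, this forces $K=\pm k$. No energy has then been lost, and the subsequence converges, contrary to assumption. So $A$ is irreducible and has non-negative index.

A bubble at a cone point contributes at least $2$ to the total index. Indeed, equivariant instantons on $S^4$ are regular and admit dilations, and the stabilizer of the isotropy representation has positive dimension. Since the total index is $1$, there are no bubbles, $A$ has index zero, and there is a single trajectory, from a generator $\alpha$ of degree $1$ to $\theta$. Its energy satisfies $0<\cs(\alpha)\le k^2/4a$. Lemma \ref{low} and (\ref{valley}) show that $\alpha=\alpha_k$.

By the gluing theorem, the number of ends of $\calm$ is a multiple of the number of trajectories from $\alpha_k$ to $\theta$. The number of ends is odd, because $\calm$ has one boundary point. Hence $\alpha_k$ exists and $\delta_1(\alpha_k)$ is odd.
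\end{proof}

Together with Lemma \ref{hbound}, this shows that $h(Y)=1$. The functionals $\delta_1u^l$ therefore span a space of dimension $2$, with basis $\delta_1,\delta_1u$. Since $\delta_1u$ vanishes in degree $1$,
\begin{equation}\label{degone}
\Ih_1(Y)=\ker\big(\delta_1:I_1(Y)\to\Q\big).
\end{equation}

\subsection{The ruled orbifold}
We now compute some matrix entries of $v$. We use wall-crossing for $b^+=1$, due to Donaldson \cite{Dirr} and Kotschick \cite{Kot}. We also use an orbifold analogue of the familiar emptiness of moduli spaces on a ruled surface for polarizations close to the fiber (see \cite{Qin}).

\begin{prop}\label{wall}
Let $K$ be odd, with $2s+5\le K\le k$. Then $\alpha_K$ and $\alpha_{K-4}$ exist, and the coefficient of $\alpha_{K-4}$ in $v(\alpha_K)$ is non-zero.
\end{prop}

\begin{proof}
Put $K'=K-4$, and let $X=N\cup_Y(-N)$ be the double of the mapping cylinder. It is a closed orbifold with six cone points, ruled by 2-spheres over $S^2(2,q,r)$, and its smooth part has trivial first homology. Its line bundles have Euler classes $me+m'e'$, where $e'$ is the class of $\Lambda^{\pm1}$ on $-N$ and
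$$e\cdot e=-\tfrac1a,\qquad e\cdot e'=0,\qquad e'\cdot e'=\tfrac1a.$$
The class $f$ dual to a regular sphere fiber is non-zero and has square zero. Choose the sign of $e'$ so that $f$ is a multiple of $e+e'$. For each metric $g$, the self-dual harmonic forms are spanned by a form $\omega_g$ in a class $e'+\lambda(g)e$, with $|\lambda(g)|<1$.

Let $E$ be the sum of a trivial real line bundle and the line bundle with Euler class $Ke+K'e'$. Its energy is
$$\kappa=\frac{K^2-K'^2}{4a}=\frac{K-2}{qr}<\frac1r.$$
So no bubbling occurs, and the moduli space $\calm_g$ of instantons on $E$ is compact for every $g$. The local terms $\sigma_i$ change sign with the orientation, so the index is $R(K)-R(K')=4$. For generic $g$, the space $\calm_g$ is a closed oriented 4-manifold of irreducible connections. Put
$$D(g)=\langle p_1(\cale),[\calm_g]\rangle\in\Z,$$
where $\cale$ is the base point fibration. We evaluate $D$ in three steps.

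\medskip
\noindent{\em Step 1: the walls.} A reduction of $E$ has Euler class $me+m'e'$, where $m^2-m'^2=K^2-K'^2$, and $m\equiv\pm K$, $m'\equiv\pm K'$ modulo $r$. The first condition gives $|m|+|m'|<8K$. Hence $m=\pm K$ and $m'=\pm K'$. So one reducible instanton occurs when $\lambda(g)=K'/K$, at most one occurs when $\lambda(g)=-K'/K$, and there are none otherwise.

Over a generic path of metrics, after a small perturbation, the parametrized moduli space is a compact oriented 5-manifold apart from the reducible points. Each of these has a neighborhood which is a cone on $\C P^2$. On this link $\cale$ is the sum of the Hopf line bundle and a trivial line, so $p_1(\cale)$ evaluates to $\pm1$. Consequently
\begin{equation}\label{jump}
D(g)-D(g')\text{ is odd whenever }|\lambda(g)|<K'/K<\lambda(g').
\end{equation}

\medskip
\noindent{\em Step 2: stretching around a fiber.} The preimage in $X$ of a small disk about the cone point of order $q$ is $G=(D^2\times S^2)/(\Z/q)$, where $\Z/q$ rotates both factors. Its boundary is $S^1\times S^2$. Insert a neck $[0,\ell]\times S^1\times S^2$ along this boundary.

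The class $f$ is represented by a form of total integral one pulled back from $[0,\ell]\times S^1$, and the $L^2$ norm of this form can be made to tend to zero as $\ell\to\infty$. Hence $(\omega_g\cdot f)/\|\omega_g\|$ tends to zero. This ratio is a constant multiple of $\sqrt{(1-\lambda)/(1+\lambda)}$, and so $\lambda(g)\to1$.

We claim that $\calm_g$ is empty for large $\ell$. Otherwise we obtain in the limit an instanton of energy at most $\kappa$ on $G$, with a cylindrical end attached. It lifts to a $\Z/q$-invariant instanton of energy less than $1$ on $D^2\times S^2$, again with a cylindrical end. Along a sequence of slices the lift converges to a flat connection on $S^1\times S^2$, and this extends flatly over $S^1\times D^3$. So the energy of the lift is that of a bundle over $S^4=(D^2\times S^2)\cup(S^1\times D^3)$, which is an integer.

The lift is therefore flat, and hence trivial. Parallel transport then identifies the isotropy representations at the two fixed points of $\Z/q$. These are $\zeta^K\oplus\R$ and $\zeta^{\pm K'}\oplus\R$ for one and the same faithful character $\zeta$. So $K\equiv\pm K'$ modulo $q$, which is impossible since $0<K'<K<q/2$. This proves the claim. Thus $D(g')=0$ for some generic $g'$ with $\lambda(g')>K'/K$.

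\medskip
\noindent{\em Step 3: stretching along $Y$.} Now insert a long neck along $Y$ instead. Since $Y$ is a homology sphere and $N$ is negative definite, the self-dual harmonic form concentrates on $-N$, and $\lambda(g)\to0$. By (\ref{jump}), $D(g)$ is odd.

Perturb the equations along the neck as on $\R\times Y$. As the neck lengthens, a sequence of solutions has a subsequence converging to a broken instanton. None of its flat limits is $\theta$. For otherwise the energy on the side of that limit containing $-N$ would be non-negative and congruent to $-K'^2/4a$ modulo $1$, and so would exceed $\kappa$. The same reasoning shows that, for a long neck, no reducibles appear while the perturbation is turned on. So the perturbation does not change $D(g)$.

Each flat limit lifts to a generator $\alpha$ for which the part of the broken instanton on the side of $N$ has energy $K^2/4a-\cs(\alpha)$ and index $R(K)-|\alpha|$. In particular
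$$K'^2/4a\le\cs(\alpha)\le K^2/4a.$$
Represent $p_1(\cale)$ by the codimension four condition which defines $v$, imposed at the middle of the neck. A limit of solutions satisfying this condition consists of instantons of index zero on $N$ and $-N$, joined by one trajectory of index four. That trajectory runs from a generator of degree $R(K)$ to one of degree $R(K')$. By Lemma \ref{low} and (\ref{valley}), these are $\alpha_K$ and $\alpha_{K'}$.

The gluing theorem now expresses $D(g)$ as a product of three factors: a count on $N$, a count on $-N$, and the coefficient of $\alpha_{K'}$ in $v(\alpha_K)$. Since $D(g)\ne0$, the proposition follows.
\end{proof}

\subsection{Self-cobordisms}
The following theorem implies Theorem 1, and is also the input for Theorem 2.

\begin{theorem}\label{rigid}
Let $n\ge0$ satisfy $4n+4\le s$. For every rational homology cobordism from $Y=\Sigma(2,q,r)$ to itself, and every $m\ge1$, the map $\phi^m\ep^n$ is non-zero on $\Ih(Y)$.
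\end{theorem}

\begin{proof}
We work in $\widetilde C(Y)$. Let $0\le i\le s/2$, so that $k-4i\ge2s+1$. By Lemma \ref{low} and (\ref{valley}), for $0\le l\le i$ the only generator of degree $1-4l$ with $(2s+1)^2\le4a\cs\le k^2$ is $\alpha_{k-4l}$. Since $v$ does not increase $\cs$, the coefficient of $\alpha_{k-4i}$ in $v^i(\alpha_k)$ is a product of the coefficients in Proposition \ref{wall}. Hence
\begin{equation}\label{survive}
v^i(\alpha_k)\notin F_0\quad\text{for }0\le i\le s/2.
\end{equation}

Next, (\ref{filt}) and Lemma \ref{low} show that $\phi(\alpha_k)\equiv c'\alpha_k$ modulo $F_0$ for some $c'\in\Q$. Applying $\delta_1$ and using (\ref{cob}), (\ref{filt}) and Proposition \ref{delta}, we find $c'=c\ne0$.

If $z$ is homogeneous of degree at most $1$, then $\delta_1(z)$ is a multiple of a non-positive power of $t$. Therefore $(\phi v-v\phi)(z)=\Delta_2\delta_1(z)$ lies in $F_0$. By induction,
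\begin{equation}\label{fixed}
\phi^m(v^i\alpha_k)\equiv c^m\,v^i\alpha_k\pmod{F_0}\quad\text{for all }i\ge0.
\end{equation}

Choose $b\in\Q$ so that $\beta=v^2\alpha_k-b\,t^{-1}\alpha_k$ lies in the kernel of $\delta_1$. By (\ref{degone}), $\beta$ represents an element of $\Ih(Y)$. Since $k^2/4a<1$, we have $t^{-1}F_{k^2/4a}\subset F_0$. So (\ref{fixed}) gives
$$\phi^m(v^2-64t^{-1})^n\beta\equiv c^m\,v^{2n+2}\alpha_k\pmod{F_0}.$$
By (\ref{survive}), this homogeneous element is non-zero. Setting $t=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Suppose that $Y$ is rationally homology cobordant to an instanton L-space. The double of the cobordism induces a nilpotent map on $\Ih(Y)$, by Theorem \ref{nilp}. This contradicts Theorem \ref{rigid} with $n=0$.
\end{proof}

\section{Infinite generation}

To prove Theorem 2 we use the exponent $n$ in Theorem \ref{rigid}. The first step is to bound the order of $\ep$-torsion in a connected sum, independently of the number of summands.

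\begin{lemma}\label{bounded}
Let $M=Y_1\#\cdots\#Y_p$, where each $Y_i$ is an integer homology sphere with $h(Y_i)>0$ and $\ep^\nu\Ih(Y_i)=0$. For every admissible $Z$ there is an even map $\iota:I(Z)\to I(M\#Z)$, commuting with $\ep$, whose image contains $\ep^{2\nu}I(M\#Z)$.
\end{lemma}

\begin{proof}
Let $H_i$ be the cokernel of the map of $\Q[x]$-modules
$$u+x:(\ker\delta_1)[x]\to I(Y_i)[x].$$
For any admissible $Z'$, the cokernel of the map $T$ associated to $Y_i$ and $Z'$ is $H_i\otimes_{\Q[x]}I(Z')$.

On $I(Y_i)/\Ih(Y_i)$, no complex eigenvector of $u$ lies in $\ker\delta_1$. So the map induced by $u+x$ modulo $\Ih(Y_i)$ is injective for every complex value of $x$, and its cokernel is free of rank one. It follows that
$$H_i=\Q[x]\,e_i\oplus\Ih(Y_i),$$
where $x$ acts on the second summand as $-u$, and $e_i$ is represented by an element of $I_\od(Y_i)[x]$. Define $\iota_i:I(Z')\to I(Y_i\#Z')$ by $\iota_i(z)=J_i(e_i\otimes z)$. By Proposition \ref{exact} this map is even and injective, and
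\begin{equation}\label{split}
\ker S_i=\iota_i(I(Z'))\oplus J_i\big(\Ih(Y_i)\otimes I(Z')\big).
\end{equation}
The second summand is annihilated by $\ep^\nu$, and so is the image of $S_i$. Put $\iota=\iota_1\cdots\iota_p$.

We claim that in $I(M\#Z)$,
$$\ker S_1\cap\cdots\cap\ker S_p\subset\iota(I(Z))+\ker\ep^\nu.$$
Let $z$ lie in the left side. Use (\ref{split}) for $i=1$ to write $z=\iota_1(y)+z'$, with $z'$ in the second summand. For $i>1$, Lemma \ref{natural} shows that $S_i$ respects the two summands of this decomposition. Since $S_iz=0$ and $\iota_1$ is injective, $S_iy=0$. The claim follows by induction on $p$.

Now $\ep^\nu I(M\#Z)$ lies in every $\ker S_i$. Applying $\ep^\nu$ once more, we land in the image of $\iota$.
\end{proof}

The 3-torus detects only the first power of $\ep$, so we replace it by $Z_g=S^1\times\Sigma_g$, with a bundle of odd degree pulled back from the surface $\Sigma_g$ of genus $g$. We need two facts. First, by Mu\~noz \cite{Munoz}, $I(Z_g)$ is generated from relative invariants of $D^2\times\Sigma_g$, all of one parity, by the even operators $u$ and $\mu(\Sigma_g)$ and the odd operators $\mu(\gamma)$, $\gamma\in H_1(\Sigma_g)$. Second, by Chen and Scaduto \cite{ChS}, $\ep$ is nilpotent on $I(Z_g)$ of order $2\lceil g/2\rceil-1$.

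Let $\tau$ be the product of the identity of $S^1$ with the hyperelliptic involution, lifted to the bundle and isotoped to fix a ball. It acts on $I(M\#Z_g)$ for every rational homology sphere $M$. It acts on first cohomology with determinant one, and so preserves homology orientations. Hence it commutes with $u$ and with the maps $W^\sharp$, $J$, $S$ and $\iota$. Define
$$B(M)\subset I(M\#Z_g)$$
to be the generalized eigenspace of $\tau$ for the eigenvalue $1$. Proposition \ref{exact} and Lemmas \ref{natural} and \ref{bounded} restrict to these summands.

The map $\tau$ fixes the relative invariants of $D^2\times\Sigma_g$, commutes with the even operators above, and anticommutes with the odd ones. So $B(S^3)$ lies in a single parity, and we shift the gradings of all the groups $B(M)$ to make this parity even. Moreover, $\ep$ has the same order of nilpotency on $B(S^3)$ as on $I(Z_g)$.

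\begin{lemma}\label{oddpart}
Let $M=M_+\#(-M_-)$, where $M_+$ and $M_-$ are as in Lemma \ref{bounded}. Then $\ep^{4\nu}B_\od(M)=0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{bounded} to $M_-$ and $-Z_g$, and dualize. This gives an even map $B(-M_-)\to B(S^3)$ whose kernel is annihilated by $\ep^{2\nu}$. Hence $\ep^{2\nu}B_\od(-M_-)=0$. Now apply Lemma \ref{bounded} to $M_+$ and $(-M_-)\#Z_g$. It shows that $\ep^{2\nu}B_\od(M)$ is contained in $\iota(B_\od(-M_-))$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Suppose that the subgroup is finitely generated. Then it is generated by finitely many of the Brieskorn spheres, say $Y_1,\dots,Y_p$. Choose $\nu$ with $\ep^\nu\Ih(Y_i)=0$ for all $i$, and choose $g$ with $\ep^{4\nu}B(S^3)\ne0$. There are infinitely many primes $q=8s+3$, so we may take $Y=\Sigma(2,q,r)$ as in Theorem 1 with $s\ge16\nu+4$.

By assumption there is a connected sum $M$ of copies of the $\pm Y_i$ for which $Y'=Y\#(-M)$ is rationally homology cobordant to an instanton L-space. Since $P$ is an instanton L-space with $h(P)=1$, we can add copies of $-P$ to $M$ to arrange that $h(Y')>0$. Lemma \ref{oddpart} still applies to $M$, because $\Ih(P)=0$. By Theorem \ref{nilp}, there are a rational homology cobordism $W'$ from $Y'$ to itself and an integer $m$ such that the induced map $\phi'$ satisfies $(\phi')^m\Ih(Y')=0$.

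Apply Proposition \ref{exact} to $Y'$ and $Z=M\#Z_g$, and let $z\in B_\od(Y'\#M)$. Since $Sz\in\Ih(Y')\otimes B(M)$, Lemma \ref{natural} gives $S(W'^\sharp)^mz=0$. So $(W'^\sharp)^mz=J\xi$ for an even element $\xi\in I(Y')\otimes B(M)$, and
$$(W'^\sharp)^{2m}z=\pm J\big((\phi')^m\otimes1\big)\xi.$$
The map $(\phi')^m$ kills $I_\ev(Y')$, so $((\phi')^m\otimes1)\xi$ lies in $I_\od(Y')\otimes B_\od(M)$. By Lemma \ref{oddpart}, $\ep^{4\nu}(W'^\sharp)^{2m}z=0$.

The manifold $Y'\#M=Y\#(-M)\#M$ is homology cobordant to $Y$. Form a rational homology cobordism $W$ from $Y$ to itself by stacking three pieces: a homology cobordism from $Y$ to $Y'\#M$, then $2m$ copies of $W'$ summed with $[0,1]\times M$, and finally a homology cobordism back to $Y$. We have shown that
\begin{equation}\label{vanish}
\ep^{4\nu}W^\sharp=0\quad\text{on }B_\od(Y).
\end{equation}

Let $\phi$ be the map induced by $W$, and let $V=\bigcap_l\phi^l(\Ih(Y))$. This space is odd, and $\phi$ is invertible on it. Theorem \ref{rigid} gives $\ep^{4\nu}V\ne0$. So $u$ has a Jordan block of size greater than $4\nu$ on $V$, with eigenvalue $8$ or $-8$. On $B(S^3)$ it has such blocks for both eigenvalues, since $u$ has degree $4$ in the relative $\Z/8$ grading and is therefore conjugate to $-u$.

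On the tensor product of two Jordan blocks with opposite eigenvalues, the kernel of $T$ is a single Jordan block for $1\otimes u$, whose size is the smaller of the two sizes. Hence there is an element $y\in\ker T\cap(V\otimes B(S^3))$ with $(1\otimes\ep^{4\nu})y\ne0$. By Proposition \ref{exact}, $y=Sz$ for some $z\in B_\od(Y)$. Then
$$S\big(\ep^{4\nu}W^\sharp z\big)=\pm(\phi\otimes\ep^{4\nu})y\ne0,$$
which contradicts (\ref{vanish}).
\end{proof}

The argument does not determine the orders of these classes in $\Theta^3_\Q/\Theta_L$, and we leave open whether the quotient has infinite rank.

\end{document}
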